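\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qab}{\QQ^{\mathrm{ab}}}
\newcommand{\Ree}{{}^2\!F_4}
\newcommand{\Suz}{{}^2\!B_2}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\PGU}{\operatorname{PGU}}
\newcommand{\PSU}{\operatorname{PSU}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\bx}{\mathbf{x}}
\let\eps=\varepsilon
\let\vhi=\varphi

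\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rems}[thm]{Remarks}
\numberwithin{equation}{section}

\begin{document}

\title{The Large Ree Groups as Galois Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every simple Ree group $\Ree(q)$ is the Galois group of a regular
extension of $\Qab(t)$, and hence a Galois group over the maximal abelian
extension $\Qab$ of the rational numbers. The realization is defined over a real
cyclotomic field. It comes from a family of covers with four branch points and
monodromy in $F_4(q)$, on which the exceptional graph automorphism acts like an
involution of the projective line; we restrict the family to a fixed point of that
involution. As a byproduct, $\Aut(\Ree(q))$ is a Galois group over $\QQ$ for
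$q=2^3,2^{11},2^{23}$ and further values of $q$.
\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

It is not known whether every finite group is a Galois group over $\Qab$, as
Shafarevich's conjecture on the absolute Galois group of this field predicts.
For simple groups much has been proved, because over $\Qab$ the rigidity
criterion needs no rationality assumptions. Belyi \cite{Be} treated the classical
groups and Malle \cite{Ma88} most of the exceptional ones; see
\cite[Sect.~II.10]{MM} for an overview. In their paper on $E_8(p)$, Guralnick and
Malle \cite{GM} single out the Suzuki and Ree groups in characteristic~$2$ as
families for which no realization over abelian number fields is available.
Later work such as \cite{GLY,HJ,Ne} concerns other groups, and to our knowledge no
group $\Ree(q)$ with $q>2$ has been realized over $\Qab$. In this paper we
realize all of them.

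Let $f\ge3$ be odd and $q=2^f$. By Zsigmondy's theorem there is a prime $\ell$
modulo which $2$ has order $f$. Let $\zeta_\ell$ be a primitive $\ell$th root of
unity. Our main result is:

\begin{thm} \label{thm:main}
 Let $K=\QQ(\zeta_\ell+\zeta_\ell^{-1})$ and let $K_0$ be the subfield with
 $[K:K_0]=f$. There is a Galois extension $N/K_0(t)$ with group
 $\Aut(\Ree(q))$ such that $K$ is the algebraic closure of $K_0$ in $N$ and
 $\Gal(N/K(t))\cong\Ree(q)$.
\end{thm}

Hilbert's irreducibility theorem yields the following two consequences.

\begin{cor} \label{cor:ab}
 For every odd $f\ge3$, the simple group $\Ree(2^f)$ is the Galois group of a
 regular extension of $\Qab(t)$. It occurs infinitely often as a Galois group
 over $\Qab$.
\end{cor}

\begin{cor} \label{cor:Q}
 Let $f\ge3$ be odd. If $2f+1$ is a prime modulo which $2$ has order $f$, then
 $\Aut(\Ree(2^f))$ is a Galois group over $\QQ$. This applies for example to
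 $f=3,11,23,35,39,51$.
\end{cor}

We do not look for a rigid tuple in the Ree group itself. Let $G$ be the algebraic
group of type $F_4$ in characteristic~$2$, and let $F$ be a Steinberg endomorphism
with $R:=G^F\cong\Ree(q)$. Then $F$ induces an involution of $F_4(q)$. We construct
covers of the $u$-line, branched at $\pm1$ and $\pm\lambda$ and with monodromy in
$F_4(q)$, on which $F$ has the same effect as $u\mapsto-u$. As $\lambda$ varies,
the fibres above the fixed point $u=0$ form a cover of a Hurwitz curve, and the
symmetry forces its monodromy into $R$.

The local monodromy classes are listed in Table~\ref{tab:classes}. Here $b\in\FF_q$
has order $\ell$, and $\alpha,\gamma$ are orthogonal long roots. The dimensions add
up to $2\dim G$.

\begin{table}[htbp]
\caption{The classes} \label{tab:classes}
\[\begin{array}{|r|l|c|l|}
\hline
 & \text{description} & \dim & \\
\hline
 C_1& x_\gamma(1)& 16& \text{long root elements}\\
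 C_2& \alpha^\vee(b)\,x_\gamma(1)& 36& \text{order }2\ell\\
 C_3& F(C_1)& 16& \text{short root elements}\\
 C_4& F(C_2)& 36& \text{order }2\ell\\
\hline
\end{array}\]
\end{table}

Let $X$ be the variety of quadruples in $C_1\times C_2\times C_3\times C_4$ with
product~$1$. The group theory behind Theorem~\ref{thm:main} is as follows.

\begin{thm} \label{thm:quad}
 There is $\bx=(r,d,s,d')\in X$ with entries in $F_4(q)$, with $s=F(r)$ and
 $d'=F(d)$, and with the following properties.
 \begin{enumerate}[\rm(a)]
  \item If $(x_1,\dots,x_4)\in X$ and $x_1x_2$ is conjugate to $rd$, then
   $(x_1,\dots,x_4)$ is conjugate to $\bx$.
  \item The group generated by $\bx$ contains $R$.
  \item The orbit of the conjugacy class of $\bx$ under the pure braid group has
   length at most~$2$.
 \end{enumerate}
\end{thm}

\begin{rems}
(a) The small Ree groups ${}^2G_2(q)$ and the Tits group $\Ree(2)'$ were already
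known to occur over $\Qab$; see \cite[Ch.~II]{MM}.\par
(b) Theorem~\ref{thm:main} does not realize the simple group $\Ree(q)$ over $\QQ$.
The classes $C_2$ and $C_4$ are not rational, and the degree of $K$ is a multiple
of $f$.\par
(c) Several ingredients are classical. Rigid triples of matrices containing a
pseudo-reflection go back to Levelt and to Belyi \cite{Be}. Realizations from short
braid orbits are due to Fried and Matzat (see \cite{FV} and \cite[Ch.~III]{MM}), and
symmetries of the branch points are used in \cite[Ch.~I]{MM}. Controlling the
Galois action through a degenerate cover is an idea of Fried, Ihara and others (see
\cite{DE,IM}). What we add is the quadruple $\bx$, and the passage from $F_4(q)$ to
$\Ree(q)$ by restriction to a fixed point.
\end{rems}

The quadruple is constructed in Section~\ref{sec:quad}. The three parts of
Theorem~\ref{thm:quad} are proved in Sections~\ref{sec:unique}, \ref{sec:gen}
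and~\ref{sec:braid}, and Theorem~\ref{thm:main} is deduced in
Section~\ref{sec:galois}. We rely on the list of maximal subgroups of $\Ree(q)$ and
on known data about unipotent classes of $F_4$. No character theory or machine
computation is needed.

\section{The Quadruple} \label{sec:quad}

Keep $f,q,\ell,b$ as above. Note that $\ell\ge7$, that $\ell\ne17$, and that
$\ell=7$ only if $q=8$. Put $\theta=2^{(f+1)/2}$ and $c=b^\theta$. Then
$c^\theta=b^2$, and for integers $m,n$,
\begin{equation} \label{eq:norm}
 b^{m+n\theta}=1\quad\Longrightarrow\quad \ell\mid m^2-2n^2 .
\end{equation}
We write $x^h=h^{-1}xh$, and $V^x$ for the fixed space of $x$ on a module $V$.
Standard facts on algebraic groups can be found in \cite{Bo,MT}.

\subsection{The group and its modules}
Let $G=F_4(k)$, where $k$ is an algebraic closure of $\FF_2$, and let $T$ be a
maximal torus. The long roots are $\pm e_i\pm e_j$. The short roots are $\pm e_i$ and
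$\frac12(\pm e_1\pm e_2\pm e_3\pm e_4)$. We write $U_\rho=\{x_\rho(t)\}$ for the
root subgroups and put $G_\rho=\langle U_\rho,U_{-\rho}\rangle$. As the characteristic
is~$2$, there are no signs in the Chevalley relations.

Define a linear map $J$ by
\[ Je_1=-e_3-e_4,\quad Je_2=e_4-e_3,\quad Je_3=-e_1-e_2,\quad Je_4=e_2-e_1 .\]
Then $J/\sqrt2$ is an orthogonal involution. Put $\rho^*=J\rho/2$ for long roots and
$\rho^*=J\rho$ for short roots. This is an involution of the root system which
exchanges the two lengths. The formulas
\[ F(x_\rho(t))=x_{\rho^*}(t^{\theta/2})\ \ (\rho\text{ long}),\qquad
   F(x_\rho(t))=x_{\rho^*}(t^{\theta})\ \ (\rho\text{ short}) \]
define a Steinberg endomorphism, which differs from the usual one
\cite[\S12.3, \S13.4]{Ca} by a Weyl group element. So $R:=G^F\cong\Ree(q)$. The
Frobenius map $\vhi\colon x_\rho(t)\mapsto x_\rho(t^2)$ commutes with $F$, and
$F^2=\vhi^f$ has fixed group $G(q)=F_4(q)$.

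The normalizer of a root subgroup of either length is parabolic, and any two parabolic
subgroups contain a common maximal torus. So a long and a short root element can be
written as $x_\rho(t)$ and $x_\tau(t')$ relative to some maximal torus. They commute
unless the angle between $\rho$ and $\tau$ is $135^\circ$, and in that case
\begin{equation} \label{eq:B2}
 \bigl(x_\rho(t)x_\tau(t')\bigr)^2=x_{\rho+\tau}(tt')\,x_{\rho+2\tau}(tt'^2).
\end{equation}
In all cases the square of their product commutes with both of them.

Let $V$ be the ideal of $\fg=\Lie(G)$ generated by the short root spaces, and let
$V'=\fg/V$. These modules are irreducible and self-dual of dimension~$26$. Their
nonzero weights are the short and the long roots respectively, and their zero
weight spaces $V_0,V'_0$ have dimension~$2$. Twisting by $F$ interchanges them up to a
Frobenius twist, and both remain irreducible for $R$ \cite[\S12]{St}.

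For a long root $\rho$ let $[\rho]\in V'$ be the image of the Chevalley basis vector.
If $\tau$ is short, then $x_\tau(t)$ fixes $V'_0$. It maps $[\rho]$ to
$[\rho]+t^2[\rho+2\tau]$ if $\rho+2\tau$ is a root, and fixes $[\rho]$ otherwise.
Every long root subgroup of $G$ determines a line in $V'$, the image of its Lie algebra.

Let $M\cong\SL_4(k)$ be generated by the $U_\rho$ with $\rho$ long and orthogonal to
$e_4$. Its natural module $E$ has weights
\begin{align*}
 \eps_1&=\tfrac12(e_1+e_2+e_3), & \eps_2&=\tfrac12(-e_1-e_2+e_3),\\
 \eps_3&=\tfrac12(-e_1+e_2-e_3), & \eps_4&=\tfrac12(e_1-e_2-e_3),
\end{align*}
and we identify $x_{\eps_i-\eps_j}(t)$ with $1+tE_{ij}$. Inspection of weights gives
\begin{equation} \label{eq:VM}
 V|_M=E\oplus E\oplus E^*\oplus E^*\oplus\Lambda^2E\oplus k^4 .
\end{equation}
Let $A\cong\SL_3(k)$ be the upper left block of $M$. Then $V'|_A$ is the direct sum of
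$\fsl_3$, three natural modules and their three duals. The summand $\fsl_3$ contains
$V_0'$, and in it $E_{ij}=[\eps_i-\eps_j]$. Two of the natural modules, and two of the
duals, have the standard bases
\begin{equation} \label{eq:triples}
 \bigl([e_1\pm e_4],[-e_2\pm e_4],[-e_3\pm e_4]\bigr),\qquad
 \bigl([-e_1\pm e_4],[e_2\pm e_4],[e_3\pm e_4]\bigr),
\end{equation}
respectively.

\subsection{A semisimple element}
We use the four mutually orthogonal roots
\[ \alpha=\eps_3-\eps_4=e_2-e_1,\quad \beta=e_4,\quad
   \gamma=\eps_1-\eps_2=e_1+e_2,\quad \delta=e_3 .\]
They satisfy $\alpha^*=\beta$ and $\gamma^*=-\delta$. Put
\[ g=\gamma^\vee(c)\,\delta^\vee(b)=\diag(g_1,g_2,g_3,g_3)\in M,\qquad
   (g_1,g_2,g_3)=(bc,\;b/c,\;1/b). \]
Then $F(g)=g^{-1}$. By \eqref{eq:norm} the five numbers $g_1,g_2,g_3,1,b$ are distinct.
Let $S\le M$ be the torus of all
$\diag(t,t,t,t^{-3})=\delta^\vee(t)\alpha^\vee(t^2)$, and put
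\[ L_1=G_\beta S,\qquad L_2=F(L_1)=G_\alpha F(S). \]
The group $L_1$ centralizes $A$ and $g$.

\begin{lem} \label{lem:cent}
 The only roots which are trivial on $g$ are $\pm\alpha$ and $\pm\beta$, and
 $C_G(g)=L_1L_2$.
\end{lem}

\begin{proof}
The values of $e_1,\dots,e_4$ on $g$ are $c,c,b^2,1$. So a long root other than
$\pm\alpha$ takes a value $b^{\pm m}$ with $m\in\{2,\theta,2\theta,\theta\pm2\}$. This
is not $1$, by \eqref{eq:norm}. The short roots are dealt with by applying $F$. Since
centralizers of semisimple elements in $G$ are connected, $C_G(g)=G_\alpha G_\beta T$,
with $G_\alpha$ and $G_\beta$ normal. Finally, $T$ is generated by $S$, $F(S)$ and the
images of $\alpha^\vee$ and $\beta^\vee$.
\end{proof}

\subsection{The four elements}
If $D=\diag(D_i)$ and $n$ is a matrix of rank one, then
\begin{equation} \label{eq:det}
 \det\bigl(Y+(1+n)D\bigr)=\det(Y+D)\Bigl(1+\sum_i\frac{n_{ii}D_i}{Y+D_i}\Bigr)
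\end{equation}
for an indeterminate $Y$. Define $a_1,a_2,a_3\in\FF_q$ by the partial fraction
decomposition
\begin{equation} \label{eq:pf}
 \frac{(Y+1)^2(Y+b)}{(Y+g_1)(Y+g_2)(Y+g_3)}=1+\sum_{i=1}^3\frac{a_ig_i}{Y+g_i}.
\end{equation}
The $a_i$ are nonzero, and setting $Y=0$ shows that their sum is $0$. With
$\mu=b^2c+1$ and $\nu=b^2+c$ they are
\begin{equation} \label{eq:a}
 a_1=\frac{(bc+1)^2}{(c+1)\mu},\qquad a_2=\frac{(b+c)^2}{(c+1)\nu},\qquad
 a_3=\frac{c\,(b+1)^4}{\mu\nu}.
\end{equation}
Let $n\in\fsl_3$ be the matrix with $n_{ij}=a_j$ for all $i,j$. Then $n^2=0$, so
$r:=1+n\in A$ is a transvection. Put
\[ d=rg,\qquad s=F(r),\qquad d'=F(d)=sg^{-1},\qquad \bx=(r,d,s,d'). \]
These elements lie in $G(q)$, and $rd=g$, $sd'=g^{-1}$.

By \eqref{eq:det}, the eigenvalues of $d$ on $E$ are $1,1,b,b^{-1}$. As $g-1$ is
invertible and $d-g$ has rank one, $\dim E^d=1$. Hence $d$ is conjugate to
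$\alpha^\vee(b)x_\gamma(1)$, and $\bx\in X$. The centralizer of $\alpha^\vee(b)$ is a
Levi subgroup of type $C_3$, of dimension $22$, in which long root elements form a
class of dimension~$6$. So $\dim C_2=36$, as stated in Table~\ref{tab:classes}. The
decompositions of $V|_M$ and $V'|_A$ give
\begin{equation} \label{eq:codim}
 \codim V^r=6,\qquad \codim V'^{\,r}=10,\qquad \codim V^d=\codim V'^{\,d'}=16 .
\end{equation}

To describe the action of $s$ on $V'$, put $\sigma_i=a_i^\theta$ and
\[ (\rho_{ij})=\begin{pmatrix}
   e_1+e_3& e_2+e_3& e_3+e_4\\
   e_1-e_3& e_2-e_3& e_4-e_3\\
   -e_2-e_4& -e_1-e_4& -e_1-e_2\end{pmatrix}. \]
The diagonal entries are $\eps_1-\eps_3$, $\eps_3-\eps_2$ and $\eps_2-\eps_1$. The six
long roots not among the $\pm\rho_{ij}$ are the $e_i-e_j$ with $i,j\in\{1,2,4\}$. We
call them \emph{exterior}. We write $v(\rho)$ for the coefficient of $[\rho]$ in
$v\in V'$.

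\begin{lem} \label{lem:s}
 The element $s$ fixes $V_0'$ and all $[\rho]$ with $\rho$ exterior, and
 \[ (s-1)[\rho_{ij}]=\sum_l\sigma_l[\rho_{lj}],\qquad
    (s-1)[-\rho_{ij}]=\sigma_i\sum_l[-\rho_{lj}]. \]
 In particular, $s$ fixes $v\in V'$ if and only if
 \begin{equation} \label{eq:sfix}
  \sum_iv(\rho_{ij})=0\quad\text{and}\quad\sum_i\sigma_i\,v(-\rho_{ij})=0
  \qquad(j=1,2,3).
 \end{equation}
\end{lem}

\begin{proof}
The exterior roots are orthogonal to the roots of $F(A)$, and
$\rho_{lj}-\rho_{ij}=2(\eps_i-\eps_l)^*$. So $F(x_{\eps_i-\eps_l}(t))$ acts on the span
of $[-\rho_{1j}],[-\rho_{2j}],[-\rho_{3j}]$ by the matrix $1+t^\theta E_{il}$. Hence $s$
acts there by the matrix obtained from $r$ by raising all entries to the power $\theta$.
On the span of the $[\rho_{ij}]$ it acts by the inverse transpose, which is the transpose
because $s^2=1$.
\end{proof}

\section{A Uniqueness Result} \label{sec:unique}

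\begin{lem} \label{lem:pair}
 If $x_1\in C_1$, $x_2\in C_2$ and $x_1x_2=g$, then $(x_1,x_2)$ is conjugate to $(r,d)$
 under $C_G(g)$.
\end{lem}

\begin{proof}
By \eqref{eq:codim}, the common fixed space of $x_1$ and $x_2$ on $V$ has dimension at
least~$4$. It lies in $V^g=V_0\oplus V_\beta\oplus V_{-\beta}$, and so equals $V^g$.
A long root element $x_\rho(t)$ acts on $V$ as $1+te_\rho$. Therefore the whole root
subgroup containing $x_1$ lies in the identity component $I$ of the pointwise
stabilizer of $V^g$.

The group $I$ is normalized by $T$, so it is generated by $(I\cap T)^\circ$ and some of
the $U_\rho$ \cite[13.20]{Bo}. A short root subgroup moves $V_0$, and a long one moves
$V_\beta$ or $V_{-\beta}$ unless it lies in $M$. Also
$(I\cap T)^\circ\le(\ker\beta)^\circ\le M$. Thus $x_1\in M$, and then $x_2=x_1g\in M$.

By \eqref{eq:VM} and \eqref{eq:codim}, $x_1=1+n'$ with $n'$ of rank one on $E$. As $g$
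has a $2$-dimensional eigenspace for $b^{-1}$, this is also an eigenvalue of $x_2$ on $E$.
The eigenvalues of $x_2$ on $V$, and so those on $E$ and $\Lambda^2E$, lie in
$\{1,b,b^{-1}\}$. Since $\det x_2=1$ and $\ell\ge7$, the eigenvalues on $E$ must be
$1,1,b,b^{-1}$. Comparing \eqref{eq:det} with \eqref{eq:pf} we get
\[ n'_{11}=a_1,\qquad n'_{22}=a_2,\qquad n'_{33}+n'_{44}=a_3 .\]
These numbers are nonzero. Write $n'$ as a column vector times a row vector. Conjugating by
$C_{\GL_4}(g)=\GL_1\times\GL_1\times\GL_2$, we can make the column equal to $(1,1,1,0)$
and the last entry of the row equal to $0$. The row is then $(a_1,a_2,a_3,0)$, so $x_1$
has become $r$. The conjugating matrix can be scaled to lie in $M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quad}(a)]
We may assume that $x_1x_2=g$. By Lemma~\ref{lem:pair} and its image under the bijection
$F$, there are $l,l'\in C_G(g)$ with $(x_1,x_2)=(r,d)^l$ and $(x_3,x_4)=(s,d')^{l'}$.
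By Lemma~\ref{lem:cent} we can write $ll'^{-1}=l_1l_2$ with $l_i\in L_i$. Now $L_1$
centralizes $r,d$ and $L_2$ centralizes $s,d'$. So $l_1^{-1}l=l_2l'$ conjugates $\bx$ to
$(x_1,\dots,x_4)$.
\end{proof}

\section{Two Generators for the Ree Group} \label{sec:gen}

We introduce two elements of $R$, which will turn out to be monodromy elements of our
cover. Let
\[ h=\delta^\vee(b)\,\alpha^\vee(b^2)\,\beta^\vee(c)\in L_1,\qquad\text{so that}\qquad
   F(h)=\gamma^\vee(c^{-1})\,\alpha^\vee(b^2)\,\beta^\vee(c)\in L_2 \]
and $g=hF(h)^{-1}$. Put
\[ y=hF(h),\qquad z=(rs)^2 .\]
Then $y\in R$ has order $\ell$. Since $h$ centralizes $r,d$ and $F(h)$ centralizes $s,d'$,
\begin{equation} \label{eq:y}
 \bx^{\,y}=\bigl(r^{g^{-1}},\,d^{g^{-1}},\,s^{g},\,d'^{\,g}\bigr).
\end{equation}
Let $T_0$ be the identity component of $\ker(e_2)\cap\ker(e_3-e_4)\le T$.

\begin{lem} \label{lem:y}
 We have $C_G(y)\le C_G(T_0)$ and
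 $V'^{\,y}\le V_0'\oplus k[e_3-e_4]\oplus k[e_4-e_3]$.
\end{lem}

\begin{proof}
On $y$ the characters $e_1,\dots,e_4$ take the values $b^m$ with
$m=-4-\theta$, $4-\theta$, $2$, $4\theta$. Up to sign, the exponent for $e_3\pm e_4$ is
$2\pm4\theta$, and the exponents for the other long roots are
\[ 8,\quad 2\theta,\quad 2\pm\theta,\quad 6\pm\theta,\quad 4\pm3\theta,\quad 4\pm5\theta .\]
For the latter, $|m^2-2n^2|$ is $34$ or a power of $2$. For $2\pm4\theta$ it is $28$.
So by \eqref{eq:norm} no long root is trivial on $y$ unless $q=8$. If $q=8$, then
$\theta=4$ and only $\pm(e_3-e_4)$ are trivial on $y$. As $F(y)=y$ and
$(e_3-e_4)^*=-e_2$, no short root other than $\pm e_2$ can be trivial on $y$. The claims
follow, since $C_G(y)$ is connected.
\end{proof}

By Lemma~\ref{lem:s}, the vector $w:=(s-1)n\in V'$ satisfies
\begin{equation} \label{eq:w}
 w(\pm\gamma)\ne0,\qquad w(\pm(e_3+e_4))\ne0,\qquad w(\pm\alpha)=0 .
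\end{equation}
Indeed, $\rho_{33}=-\gamma$ and $\rho_{13}=e_3+e_4$, the only nonzero coefficients of $n$
in the two third columns are those at $\pm\rho_{33}$, and $\alpha$ is exterior.

In particular $r$ and $s$ do not commute, so $z$ is an involution of the form
\eqref{eq:B2}, and $F(z)=z^{-1}=z$. Let $Z$ be the product of the two root subgroups on
the right of \eqref{eq:B2}. Their roots form an angle of $45^\circ$, so $Z$ is the centre of
a maximal unipotent subgroup of $G$, and $N_G(Z)$ is parabolic. The group $Z$ is $F$-stable,
being the commutator of the root subgroups containing $r$ and $s$. The line of the long root
subgroup of $Z$ is $kw$.

The next lemma expresses the known fact that $z$ is a root involution of $R$ in the sense
of Timmesfeld \cite{Ti}.

\begin{lem} \label{lem:three}
 The product of $z$ with any $R$-conjugate of $z$ has order prime to~$3$.
\end{lem}

\begin{proof}
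Choose an $F$-stable maximal torus normalizing both $Z$ and the corresponding conjugate of
$Z$. Write these two groups as $U_{\rho_i}U_{\tau_i}$ with $\rho_i$ long and $\tau_i$ short
($i=1,2$). The isometry induced by $F$ interchanges $\rho_i/\sqrt2$ and $\tau_i$, so it
fixes $v_i=\rho_i/\sqrt2+\tau_i$. If $v_1+v_2\ne0$, this vector has positive inner product
with all four roots, and the two involutions generate a $2$-group. Otherwise
$\rho_2=-\rho_1$ and $\tau_2=-\tau_1$, because $\sqrt2$ is irrational. Then both involutions
lie in an $F$-stable subgroup of type $B_2$. Its group of fixed points $\Suz(q)$ has order
prime to~$3$.
\end{proof}

\begin{lem} \label{lem:par}
 No proper $F$-stable parabolic subgroup of $G$ contains both $y$ and $z$.
\end{lem}

\begin{proof}
Let $P$ be an $F$-stable parabolic subgroup containing $y$ and $z$. Choose a cocharacter
defining $P$, and let $W\le V'$ be the sum of its weight spaces of nonnegative weight. Then
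$W$ is $P$-stable. Every long root subgroup is normalized by some maximal torus of $P$, so it
lies in $P$ if and only if its line lies in $W$. Similarly, both factors of $Z$ are root
subgroups for a maximal torus of $P$. As $z\in P$ has nontrivial components in both, we get
$Z\le P$. Hence $w\in W$.

A maximal torus of $P$ containing $y$ centralizes $T_0$ by Lemma~\ref{lem:y}, and so contains
$T_0$. Thus $W$ contains the components of $w$ in the weight spaces of $T_0$. No other weight
of $V'$ agrees with $e_3+e_4$ on $T_0$, and the only other weight agreeing with $\gamma$ on
$T_0$ is $-\alpha$. So \eqref{eq:w} shows that $[\pm\gamma]$ and $[\pm(e_3+e_4)]$ lie in $W$.
Therefore $P$ contains $G_\gamma$ and $G_{e_3+e_4}$, and also their images $G_{e_3}$ and
$G_{e_1}$ under $F$. The four roots involved are linearly independent. So $P$ contains $T$ and
has a Levi subgroup of semisimple rank~$4$, that is, $P=G$.
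\end{proof}

\begin{lem} \label{lem:vec}
 The elements $y$ and $z$ have no common nonzero fixed vector in $V'$.
\end{lem}

\begin{proof}
Let $v$ be fixed by both. By Lemma~\ref{lem:y},
$v=v_0+t[\rho_{23}]+t'[-\rho_{23}]$ with $v_0\in V_0'$, and $zv=v$ means that $rsv=srv$. Since
$s$ does not change coefficients at exterior roots, $r(s-1)v$ has coefficient $0$ at every
exterior root. By Lemma~\ref{lem:s},
\[ (s-1)v=t\sum_l\sigma_l[\rho_{l3}]+t'\sigma_2\sum_l[-\rho_{l3}] .\]
Here $[\pm\rho_{33}]$ lie in $\fsl_3$. The other four basis vectors lie one in each of the four
$A$-submodules \eqref{eq:triples}, and each of these submodules has an exterior weight different
from $\pm\rho_{13},\pm\rho_{23}$. All off-diagonal entries of the $3\times3$ matrix $r$ are
nonzero. Hence $t=t'=0$.

So $v=\diag(v_1,v_2,v_3)\in\fsl_3$. Then $sv=v$, and thus $s$ fixes the image of $v$ under $r$,
which is the matrix $(1+n)v(1+n)\in\fsl_3$. Its off-diagonal entries are its coefficients at the
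$\pm\rho_{jj}$, so they vanish by \eqref{eq:sfix}. They equal $a_j(v_i+v_j+\sum_la_lv_l)$ for
$i\ne j$. It follows that $v_1=v_2=v_3$, and as $v$ has trace $0$, that $v=0$.
\end{proof}

\begin{thm} \label{thm:gen}
 We have $R=\langle y,z\rangle$.
\end{thm}

\begin{proof}
By Malle \cite{Ma91}, with the correction for $q=8$ due to Craven \cite[Rem.~4.11]{Cr}, every
maximal subgroup of $R$ is one of the following (see also \cite{LSS}):
\begin{enumerate}[\rm(1)]
 \item $P^F$, for a proper $F$-stable parabolic subgroup $P$;
 \item $\Suz(q)\wr2$ or $\Sp_4(q){:}2$, normalizing a subsystem subgroup of type $B_2B_2$;
 \item $\SU_3(q){:}2$, $\PGU_3(q){:}2$, or, for $q=8$, $\PGL_2(13)$;
 \item a torus normalizer of order dividing $96(q+1)^2(q^2+1)^2(q^4-q^2+1)$;
 \item $\Ree(q_0)$, where $q=q_0^p$ for a prime $p$.
\end{enumerate}
Suppose that one of them contains $y$ and $z$. Case (1) is excluded by Lemma~\ref{lem:par}.

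In case (2), the long roots of $B_2B_2$ form four mutually orthogonal pairs. So the image in
$V'$ of a long coroot of $B_2B_2$ is a nonzero fixed vector of $B_2B_2$. It spans the fixed
space, which is a proper subspace of the zero weight space. The groups in (2) normalize this
line and have no nontrivial quotient of odd order. So they fix it pointwise, contrary to
Lemma~\ref{lem:vec}.

In case (3), every involution inverts an element of order $3$ in the non-abelian composition
factor, contrary to Lemma~\ref{lem:three}. For $\PGL_2(13)$ this can be seen in a dihedral
subgroup of order $24$. An involutory automorphism of $\PSU_3(q)$ is conjugate either to a
transvection, which lies in a subgroup $\SL_2(2)\cong S_3$, or to the map raising matrix entries
in an orthonormal basis to the $q$th power. The latter inverts $\diag(\omega,\omega^{-1},1)$ with
$\omega$ of order $3$, since $q\equiv2\pmod 3$.

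Finally, the groups in (4) and (5) have order prime to $\ell$, the order of $y$. In (4) this is
because $q\equiv1\pmod\ell$. In (5), $q_0$ has odd prime order modulo $\ell$, while
$|\Ree(q_0)|=q_0^{12}(q_0^6+1)(q_0^4-1)(q_0^3+1)(q_0-1)$.
\end{proof}

Let $H\le G(q)$ be the group generated by the entries of $\bx$. We can now prove
Theorem~\ref{thm:quad}(b).

\begin{cor} \label{cor:H}
 The group $H$ contains $R$. In particular, $H$ is irreducible on $V$ and on $V'$, and
 $C_G(H)=1$.
\end{cor}

\begin{proof}
By \eqref{eq:y}, $y$ normalizes $H$, and $z\in H$. So $H\cap R$ is a nontrivial normal subgroup
of the simple group $R$. The last assertion follows from Schur's lemma, as $G$ is faithful on $V$
and has trivial centre.
\end{proof}

\section{The Braid Orbit} \label{sec:braid}

Put $g'=ds$. The main point of this section is that $g'^{\,2}$ lies in the identity component of
the centralizer of $g'$. We begin by producing fixed vectors.

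\begin{lem} \label{lem:two}
 The common fixed space of $d$ and $s$ on $V'$ has dimension at least~$2$.
\end{lem}

\begin{proof}
Let $d_0=(1+n)\diag(g_1,g_2,g_3)$ be the upper left block of $d$. By \eqref{eq:pf}, the column
$(p_i)$ and the row $(p_i')$ given by
\[ p_i=\frac1{g_i+b},\qquad p_i'=\frac{a_ig_i}{g_i+b} \]
are right and left eigenvectors of $d_0$ for the eigenvalue $b$. On the natural modules in
\eqref{eq:triples}, $d$ acts as $b^{-1}d_0$. So $d$ fixes the four vectors
\begin{align*}
 v^\pm&=p_1[e_1\pm e_4]+p_2[-e_2\pm e_4]+p_3[-e_3\pm e_4],\\
 v'^\pm&=p_1'[-e_1\pm e_4]+p_2'[e_2\pm e_4]+p_3'[e_3\pm e_4].
\end{align*}
Consider the two choices
\[ \kappa_i=1\quad(i=1,2,3)\qquad\text{or}\qquad
   \kappa_i=\frac{g_i+b}{g_i+1}\quad(i=1,2,3). \]
Then $(\kappa_ip_i)$ and $(\kappa_ip_i')$ are eigenvectors of $d_0$ for the eigenvalue $b$ or $1$
respectively. In both cases the matrix $B$ with $B_{ij}=\kappa_i\kappa_jp_ip_j'$ commutes with
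$d_0$, so $d$ fixes $B+\tr(B)\cdot1\in\fsl_3$. The two elements of $\fsl_3$ so obtained are
linearly independent, since in the second case the $\kappa_i$ are distinct.

It remains to find, in both cases, scalars $t_1,\dots,t_4$ such that $s$ fixes
\[ B+\tr(B)\cdot1+t_1v^++t_2v^-+t_3v'^++t_4v'^- .\]
The conditions \eqref{eq:sfix} read
\begin{align*}
 B_{13}+t_2p_2&=0, & \sigma_1B_{31}+\sigma_3t_3p_2'&=0,\\
 B_{32}+t_4p_1'&=0, & \sigma_2B_{23}+\sigma_3t_1p_1&=0,\\
 B_{21}+t_1p_3+t_3p_3'&=0, & \sigma_3B_{12}+\sigma_1t_2p_3+\sigma_2t_4p_3'&=0 .
\end{align*}
The first two lines determine the $t_i$. Put $m_i=p_ip_i'$. After substitution, each of the two
equations in the last line becomes
\begin{equation} \label{eq:key}
 \frac{\sigma_2}{m_1\kappa_1}+\frac{\sigma_1}{m_2\kappa_2}+\frac{\sigma_3}{m_3\kappa_3}=0 .
\end{equation}
We have $g_1+b=b(c+1)$, $g_2+b=b(c+1)/c$ and $g_3+b=(b+1)^2/b$. Raising to the power $\theta$
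sends $b$ to $c$ and $c$ to $b^2$. So \eqref{eq:a} gives
\begin{gather*}
 m_1=\frac{c(bc+1)^2}{b(c+1)^3\mu},\qquad m_2=\frac{c(b+c)^2}{b(c+1)^3\nu},\qquad
 m_3=\frac{bc}{\mu\nu},\\
 \sigma_1=\frac{\mu^2}{(b+1)^2(bc+1)^2},\qquad \sigma_2=\frac{\nu^2}{(b+1)^2(b+c)^2},\qquad
 \sigma_3=\frac{b^2(c+1)^4}{(bc+1)^2(b+c)^2}.
\end{gather*}
Hence
\[ \frac{\sigma_2}{m_1}:\frac{\sigma_1}{m_2}:\frac{\sigma_3}{m_3}
   \;=\;\nu:\mu:(c+1)(b+1)^2 .\]
As $\mu+\nu=(c+1)(b+1)^2$, equation \eqref{eq:key} holds in the first case. In the second case
$\kappa_i^{-1}=1+(b+1)/(g_i+b)$, and \eqref{eq:key} follows from the first case together with
\[ \frac{\nu}{g_1+b}+\frac{\mu}{g_2+b}+\frac{(c+1)(b+1)^2}{g_3+b}
   =\frac{\nu+c\mu}{b(c+1)}+b(c+1)=0 .\qedhere\]
\end{proof}

\begin{cor} \label{cor:three}
 We have $\dim V'^{\,g'}\ge3$.
\end{cor}

\begin{proof}
We have $g'd'r=1$. Like every element of $G$, the element $g'$ has a nonzero fixed vector on $V'$.
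So by \eqref{eq:codim} the codimensions of the fixed spaces of $g',d',r$ add up to less than
$2\dim V'$. As $V'$ is self-dual, Scott's Lemma \cite{Sc} shows that $d'$ and $r$ have a common
nonzero fixed vector. It is fixed by $g'$. By Corollary~\ref{cor:H} it does not lie in the space of
Lemma~\ref{lem:two}.
\end{proof}

\begin{lem} \label{lem:square}
 If $x\in G$ satisfies $\dim V'^{\,x}\ge3$, then $x^2\in C_G(x)^\circ$.
\end{lem}

\begin{proof}
Let $x=x_sx_u$ be the Jordan decomposition. In characteristic $2$, the group $L=C_G(x_s)$ is $G$,
a proper Levi subgroup, or of type $A_2\tilde A_2$.

Suppose that $L=G$. A regular unipotent element has only two Jordan blocks on $V$
\cite[Table~3]{La}, and so on $V'$. Thus $x$ is not regular. The component group of the centralizer
of a non-regular unipotent element of $G$ is trivial, cyclic of order $2$, $S_3$, or dihedral of
order $8$ (see \cite{Sh} or \cite[Table~22.1.4]{LS}). The image of $x$ is central in this group,
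so has order at most~$2$.

If $L$ is a proper Levi subgroup, then $Z(L)$ is connected, and $L/Z(L)$ is a product of adjoint
groups of types $A$, $B$ and $C$. In these, the component groups of unipotent centralizers are
elementary abelian $2$-groups \cite{LS}. So the same holds for $C_G(x)=C_L(x_u)$.

In the last case, $x_s$ is central in the long factor $\SL_3(k)$ of $L$, and $V'^{\,x_s}$ is the Lie
algebra of that factor. A regular unipotent element of $\SL_3(k)$ has a $2$-dimensional fixed space
on $\fsl_3$. So the component of $x_u$ in this factor is trivial or a transvection. Its centralizer
in the factor is then connected, whence $x_s\in C_G(x)^\circ$. Also $x_u\in C_G(x)^\circ$, since
every unipotent element of $\SL_3(k)$ lies in a connected abelian subgroup.
\end{proof}

The braid group on three strings acts from the right on quadruples with product $1$ by
\[ (x_1,x_2,x_3,x_4)Q_1=(x_2,x_1^{x_2},x_3,x_4),\qquad
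   (x_1,x_2,x_3,x_4)Q_2=(x_1,x_3,x_2^{x_3},x_4). \]
Thus $Q_i^2$ conjugates $x_i$ and $x_{i+1}$ by their product. On conjugacy classes of quadruples,
the central element $(Q_1Q_2)^3$ acts trivially. The pure braid group on four strings acts on these
classes through the pure mapping class group of the sphere with four punctures, which is generated
by the Dehn twists $Q_1^2$ and $Q_2^2$. We write $[\bx]$ for the $G$-class of $\bx$.

\begin{prop} \label{prop:Q2}
 We have $[\bx]Q_2^4=[\bx]$.
\end{prop}

\begin{proof}
Let $\bx'\in X$ be any quadruple generating $H$. The image of the differential at $\bx'$ of the
product map $C_1\times\dots\times C_4\to G$ contains, after translation to the identity, the
subspace $\sum_{x\in H}(x-1)\fg$. By Corollary~\ref{cor:H} this is all of $\fg$. So $X$ is smooth
of dimension $104-52=52$ at $\bx'$. The stabilizer of $\bx'$ is trivial, and hence its $G$-orbit is
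open in $X$.

Now consider the morphism
\[ C_G(g')^\circ\longrightarrow X,\qquad e\longmapsto(r,d^{\,e},s^{e},d') .\]
It maps $1$ to $\bx$. By Corollary~\ref{cor:three} and Lemma~\ref{lem:square}, its domain contains
$g'^{\,2}$, which is mapped to $\bx Q_2^4$. Both quadruples generate $H$. So the preimages of their
$G$-orbits are nonempty open subsets of an irreducible variety. They meet, and the two orbits
coincide.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quad}(c)]
By part (a), $Q_1^2$ fixes $[\bx]$. In the braid group we have
\[ Q_1^2Q_2^2=(Q_1Q_2)^3\cdot Q_2^{-1}Q_1^{-2}Q_2 .\]
The first two entries of $\bx Q_2^{-1}$ are a long and a short root element. They commute with the
square of their product, so $Q_1^4$ fixes $\bx Q_2^{-1}$. Therefore $(Q_1^2Q_2^2)^2$ fixes $[\bx]$.
With Proposition~\ref{prop:Q2} this gives
\[ [\bx]Q_2^2\,Q_1^2=[\bx]Q_1^2Q_2^2Q_1^2=[\bx]Q_2^{-2}=[\bx]Q_2^2 .\]
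So the set $\{[\bx],[\bx]Q_2^2\}$ is stable under $Q_1^2$ and $Q_2^2$.
\end{proof}

\section{The Galois Realization} \label{sec:galois}

\subsection{The family of covers}
Consider the $K_0$-varieties
\[ \mathcal U=\PP^1\setminus\{0,\pm1,\infty\},\qquad
   \mathcal W=\{(\lambda,u)\in\mathcal U\times\PP^1\mid u\ne\pm1,\pm\lambda\}, \]
with the base points $2$ and $(2,0)$. Let $\Pi$ be the \'etale fundamental group of $\mathcal U$,
and let $\Pi^g$ be the kernel of $\Pi\to\Gal(\overline\QQ/K_0)$. Let $\pi$ be the fundamental group
of the geometric fibre $\PP^1\setminus\{\pm1,\pm2\}$ of $\mathcal W\to\mathcal U$. The section $u=0$
splits the homotopy sequence \cite[Exp.~XIII]{SGA}, so that $\pi_1(\mathcal W)=\pi\rtimes\Pi$.

The involution $\iota(\lambda,u)=(\lambda,-u)$ fixes this section pointwise. So it induces an
automorphism of $\pi$ which commutes with the action of $\Pi$.

Let $\omega_1$ be the positive loop around $1$ which reaches it from $0$ along the real axis. Let
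$\omega_2$ be the positive loop around $2$ which reaches it through the upper half plane. Put
$\omega_3=\iota(\omega_1)$ and $\omega_4=\iota(\omega_2)$. These elements generate $\pi$, subject
only to $\omega_1\omega_2\omega_3\omega_4=1$. Let $\psi\colon\pi\to G(q)$ send
$(\omega_1,\dots,\omega_4)$ to $\bx$. Then
\begin{equation} \label{eq:sym}
 \psi\circ\iota=F\circ\psi .
\end{equation}

Let $\chi$ be the cyclotomic character. For $\tau\in\pi_1(\mathcal W)$, the element
$\tau\omega_i\tau^{-1}$ is conjugate in $\pi$ to $\omega_i^{\chi(\tau)}$. By the definition of $K_0$
we have $\chi(\tau)\equiv\pm2^j\pmod\ell$ for a unique $j\in\ZZ/f$. The map $\tau\mapsto j$ induces
an isomorphism $\Gal(K/K_0)\cong\ZZ/f$.

Put $\tilde G=G(q)\rtimes\langle\vhi\rangle$, where $\vhi$ now has order $f$. The involution $F$
extends to $\tilde G$, fixing $\vhi$, and its group of fixed points is
$R\rtimes\langle\vhi\rangle=\Aut(R)$. For odd $m$ prime to $\ell$, the element $d^m$ is conjugate in
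$G$ to $\alpha^\vee(b^m)x_\gamma(1)$. Looking at eigenvalues on $V$, we see that
\begin{equation} \label{eq:powers}
 d^m\text{ is conjugate to }\vhi^j(d)\quad\Longleftrightarrow\quad m\equiv\pm2^j\pmod\ell .
\end{equation}
With Corollary~\ref{cor:H} this shows that $H$ has trivial centralizer in $\tilde G$.

The group $\Pi$ acts on the finite set of $\tilde G$-classes of continuous homomorphisms
$\pi\to G(q)$. Let $\Pi_\psi$ be the stabilizer of the class of $\psi$, and put
$\Pi_\psi^g=\Pi_\psi\cap\Pi^g$. For $\tau\in\Pi_\psi$ there is a unique $\varrho(\tau)\in\tilde G$
with
\[ \psi(\tau\omega\tau^{-1})=\varrho(\tau)\,\psi(\omega)\,\varrho(\tau)^{-1}
   \qquad\text{for all }\omega\in\pi ,\]
and $\varrho\colon\Pi_\psi\to\tilde G$ is a continuous homomorphism. By \eqref{eq:powers},
\begin{equation} \label{eq:coset}
 \varrho(\tau)\in G(q)\vhi^j\quad\Longleftrightarrow\quad\chi(\tau)\equiv\pm2^j\pmod\ell .
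\end{equation}
Note also that an element of $G$ conjugating $\bx$ to a quadruple in $G(q)$ lies in $G(q)$, since it
is unique.

\subsection{The Hurwitz curve}
Let $\mathcal H\to\mathcal U$ be the connected finite \'etale cover corresponding to $\Pi_\psi$.

\begin{prop} \label{prop:descent}
 The group $\Pi_\psi$ maps onto $\Gal(\overline\QQ/K_0)$. That is, $\mathcal H$ is geometrically
 connected.
\end{prop}

\begin{proof}
We look at $\mathcal W$ near the place where $\lambda$ and $u$ both tend to $1$. The substitution
$u=1+\xi$, $\lambda=1+\xi\eta$ defines a morphism
\[ \operatorname{Spec}K_0[[\xi,\eta]][1/(\xi\eta)]\longrightarrow\mathcal W, \]
because $u-\lambda=\xi(1-\eta)$. By Abhyankar's lemma \cite[Exp.~XIII]{SGA}, the fundamental group of
the source is an extension of $\Gal(\overline\QQ/K_0)$ by $\hat\ZZ(1)^2$. The element $(1,-1)$ of
$\hat\ZZ(1)^2$ is represented by a loop on which $\xi$ and $\eta$ turn once in opposite directions.
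Along it $\lambda$ is constant, and $u$ runs once around a circle enclosing $1$ and $\lambda$. So for
a suitable choice of connecting path, this element maps to $\omega_1\omega_2$. Hence there is a
subgroup $\Delta\le\pi_1(\mathcal W)$ which maps onto $\Gal(\overline\QQ/K_0)$ and satisfies
\[ \tau\,\omega_1\omega_2\,\tau^{-1}=(\omega_1\omega_2)^{\chi(\tau)}\qquad(\tau\in\Delta). \]

Let $\tau\in\Delta$ with $\chi(\tau)\equiv\pm2^j\pmod\ell$, and put
$x_i=\vhi^{-j}\bigl(\psi(\tau\omega_i\tau^{-1})\bigr)$. By \eqref{eq:powers} and its image under $F$,
we have $(x_1,\dots,x_4)\in X$. Moreover $x_1x_2=\vhi^{-j}(g^{\chi(\tau)})=g^{\pm1}$. This is conjugate
to $g$, since $-1$ lies in the Weyl group. By Theorem~\ref{thm:quad}(a), $(x_1,\dots,x_4)$ is conjugate
to $\bx$. So the image of $\tau$ in $\Pi$ lies in $\Pi_\psi$.
\end{proof}

\begin{prop} \label{prop:rational}
 The function field of $\mathcal H$ is a rational function field $K_0(t)$.
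\end{prop}

\begin{proof}
By Proposition~\ref{prop:descent}, the degree of $\mathcal H\to\mathcal U$ is the length of the
$\Pi^g$-orbit of the class of $\psi$. On classes of quadruples, $\Pi^g$ acts through the pure mapping
class group of the sphere with four punctures. So by Theorem~\ref{thm:quad}(c) the degree is at
most~$2$.

When $\lambda$ runs around $1$, the point $\lambda$ circles $1$, and at the same time $-\lambda$
circles $-1$. The resulting mapping class is the product of the Dehn twists about two curves, one
enclosing each pair. On the sphere with four punctures these curves are isotopic. So the mapping class
is a square, and it acts trivially on a braid orbit of length at most~$2$. The same holds for
$\lambda=-1$. Thus the cover is ramified at most over $0$ and $\infty$. Its function field is therefore
$K_0(\lambda)$ or $K_0(\sqrt{a\lambda})$ for some $a\in K_0^\times$.
\end{proof}

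\subsection{The monodromy group}

\begin{prop} \label{prop:image}
 We have $\varrho(\Pi^g_\psi)=R$ and $\varrho(\Pi_\psi)=\Aut(R)$.
\end{prop}

\begin{proof}
Let $\tau\in\Pi_\psi$ and $\omega\in\pi$. Since $\iota$ commutes with $\tau$, equation \eqref{eq:sym}
gives
\[ F\bigl(\psi(\tau\omega\tau^{-1})\bigr)=\psi\bigl(\tau\,\iota(\omega)\,\tau^{-1}\bigr)
   =\varrho(\tau)\,F(\psi(\omega))\,\varrho(\tau)^{-1}. \]
The left hand side is also the conjugate of $F(\psi(\omega))$ by $F(\varrho(\tau))$. As $F(H)=H$ has
trivial centralizer, $F$ fixes $\varrho(\tau)$. So $\varrho(\Pi_\psi)\le\Aut(R)$, and
$\varrho(\Pi_\psi^g)\le R$ by \eqref{eq:coset}.

We now compute two elements of the image. First let $\lambda$ move from $2$ along the real axis towards
$1$, go once around $1$, and return. This acts on $\pi$ as the product of the Dehn twists about curves
enclosing the segments $[1,2]$ and $[-2,-1]$. The base point $0$ lies outside both. Up to replacing the
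loop by its inverse, it conjugates $\omega_1,\omega_2$ by $\omega_1\omega_2$, and $\omega_3,\omega_4$ by
$\omega_3\omega_4$. Since $\psi(\omega_1\omega_2)=g$ and $\psi(\omega_3\omega_4)=g^{-1}$, equation
\eqref{eq:y} shows that this loop lies in $\Pi_\psi^g$ and is mapped to $y^{\pm1}$.

Next let $\lambda$ run around the circle $|\lambda|=2$. This acts as the Dehn twist about the circle
$|u|=3/2$, which encloses $\pm1$ and the base point. Up to replacing the loop by its inverse, it fixes
$\omega_1$ and $\omega_3$, conjugates $\omega_2$ by $\omega_3\omega_1$, and conjugates $\omega_4$ by
$\omega_1\omega_3$. Now $(sr)^2=(rs)^2=z$ commutes with $r$ and $s$. So the square of the loop
transforms $\bx$ into $(r,d^z,s,d'^{\,z})=\bx^z$. Hence it lies in $\Pi_\psi^g$ and is mapped to $z$.

By Theorem~\ref{thm:gen} we conclude that $\varrho(\Pi^g_\psi)=R$. By Proposition~\ref{prop:descent} and
\eqref{eq:coset}, $\varrho(\Pi_\psi)$ maps onto $\Aut(R)/R$.
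\end{proof}

\subsection{Completion of the proofs}
By Propositions~\ref{prop:rational} and~\ref{prop:image}, the kernel of $\varrho$ defines a Galois
extension $N/K_0(t)$ with group $\Aut(R)$ and geometric Galois group $R$. The fixed field of $R$ is
$K(t)$, by \eqref{eq:coset}. So $N/K(t)$ is regular with group $R$. This proves Theorem~\ref{thm:main}.

Extending constants to $\Qab$ gives the first assertion of Corollary~\ref{cor:ab}. By Hilbert's
irreducibility theorem, $K$ has infinitely many linearly disjoint Galois extensions with group $R$. As
$R$ is perfect, their compositum is linearly disjoint from $\Qab$ over $K$, which gives the second
assertion. Finally, if $\ell=2f+1$, then $K_0=\QQ$, and Corollary~\ref{cor:Q} follows by specializing
$N/\QQ(t)$. \qed

\begin{thebibliography}{LSS92}

\bibitem[Be79]{Be}
{\sc G. V. Belyi}, Galois extensions of a maximal cyclotomic field. Izv. Akad. Nauk SSSR Ser. Mat.
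{\bf43} (1979), 267--276.

\bibitem[Bo91]{Bo}
{\sc A. Borel}, \emph{Linear Algebraic Groups}. Second edition. Springer, New York, 1991.

\bibitem[Ca72]{Ca}
{\sc R. W. Carter}, \emph{Simple Groups of Lie Type}. Wiley, London, 1972.

\bibitem[Cr23]{Cr}
{\sc D. A. Craven}, The maximal subgroups of the exceptional groups $F_4(q)$, $E_6(q)$ and
${}^2\!E_6(q)$ and related almost simple groups. Invent. Math. {\bf234} (2023), 637--719;
arXiv:2103.04869.

\bibitem[DE06]{DE}
{\sc P. D\`ebes, M. Emsalem}, Harbater--Mumford components and towers of moduli spaces.
J. Inst. Math. Jussieu {\bf5} (2006), 351--371.

\bibitem[FV91]{FV}
{\sc M. Fried, H. V\"olklein}, The inverse Galois problem and rational points on moduli spaces.
Math. Ann. {\bf290} (1991), 771--800.

\bibitem[GLY16]{GLY}
{\sc R. M. Guralnick, F. L\"ubeck, J. Yu}, Rational rigidity for $F_4(p)$. Adv. Math. {\bf302}
(2016), 48--58.

\bibitem[GM14]{GM}
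{\sc R. M. Guralnick, G. Malle}, Rational rigidity for $E_8(p)$. Compos. Math. {\bf150} (2014),
1679--1702.

\bibitem[HJ+26]{HJ}
{\sc X. Huang, B. Jackson, K.-H. Lee, B. Poonen, R. Pries, S. Zhang}, The Mathieu group $M_{23}$ is
a Galois group over $\QQ$. Preprint, arXiv:2608.08538.

\bibitem[IM95]{IM}
{\sc Y. Ihara, M. Matsumoto}, On Galois actions on profinite completions of braid groups.
Contemp. Math. {\bf186} (1995), 173--200.

\bibitem[La95]{La}
{\sc R. Lawther}, Jordan block sizes of unipotent elements in exceptional algebraic groups.
Comm. Algebra {\bf23} (1995), 4125--4156.

\bibitem[LSS92]{LSS}
{\sc M. W. Liebeck, J. Saxl, G. M. Seitz}, Subgroups of maximal rank in finite exceptional groups of
Lie type. Proc. London Math. Soc. (3) {\bf65} (1992), 297--325.

\bibitem[LS12]{LS}
{\sc M. W. Liebeck, G. M. Seitz}, \emph{Unipotent and Nilpotent Classes in Simple Algebraic Groups
and Lie Algebras}. Amer. Math. Soc., Providence, RI, 2012.

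\bibitem[Ma88]{Ma88}
{\sc G. Malle}, Exceptional groups of Lie type as Galois groups. J. reine angew. Math. {\bf392}
(1988), 70--109.

\bibitem[Ma91]{Ma91}
{\sc G. Malle}, The maximal subgroups of ${}^2\!F_4(q^2)$. J. Algebra {\bf139} (1991), 52--69.

\bibitem[MM99]{MM}
{\sc G. Malle, B. H. Matzat}, \emph{Inverse Galois Theory}. Springer, Berlin, 1999.

\bibitem[MT11]{MT}
{\sc G. Malle, D. Testerman}, \emph{Linear Algebraic Groups and Finite Groups of Lie Type}.
Cambridge University Press, Cambridge, 2011.

\bibitem[Ne26]{Ne}
{\sc S. Nesterov}, Simple Lie groups of type $A_n$ as Galois groups over $\QQ$. Preprint,
arXiv:2604.27402.

\bibitem[Sc77]{Sc}
{\sc L. L. Scott}, Matrices and cohomology. Ann. of Math. {\bf105} (1977), 473--492.

\bibitem[SGA1]{SGA}
{\sc A. Grothendieck}, \emph{Rev\^etements \'etales et groupe fondamental}. Lecture Notes in Math.
224. Springer, Berlin, 1971.

\bibitem[Sh74]{Sh}
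{\sc K. Shinoda}, The conjugacy classes of Chevalley groups of type $(F_4)$ over finite fields of
characteristic $2$. J. Fac. Sci. Univ. Tokyo {\bf21} (1974), 133--159.

\bibitem[St63]{St}
{\sc R. Steinberg}, Representations of algebraic groups. Nagoya Math. J. {\bf22} (1963), 33--56.

\bibitem[Ti75]{Ti}
{\sc F. G. Timmesfeld}, Groups generated by root-involutions. I. J. Algebra {\bf33} (1975), 75--134.

\end{thebibliography}
\end{document}
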